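\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\title[Nonradial Fock spaces and convex domains]{Complete interpolating sequences for nonradial Fock spaces and exponential bases in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\varphi$ be a regular subharmonic weight, not assumed to be radial or doubling. We prove that the Fock space $\cF^p_\varphi$, $1\le p\le\infty$, has a complete interpolating sequence if and only if the integral of $\sqrt{\Delta\varphi}$ over every disc is at most a constant times the radius. For $1<p<\infty$ we describe all such sequences. The necessity comes from a packing inequality valid in general spaces of entire functions. The same inequality shows that the Smirnov or Bergman space of a bounded convex domain has an unconditional basis of exponentials only if the domain is a polygon. This is the converse of theorems of Levin--Lyubarskii and Isaev.
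\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\varphi$ be a subharmonic function in $\C$ and let $1\le p\le\infty$. The \emph{Fock space} $\cF^p_\varphi$ consists of the entire functions $f$ with
\[
\|f\|_{p,\varphi}:=\|fe^{-\varphi}\|_{L^p(\C,dm)}<\infty ,
\]
where $m$ is area measure. More generally, let $X\ne\{0\}$ be a Banach space of entire functions with bounded point evaluations $L_z:f\mapsto f(z)$. We always assume the \emph{division property}: if $f\in X$ and $f(a)=0$, then $f/(z-a)\in X$. Put $k(z):=\|L_z\|>0$. A set $\Lambda\subset\C$ is a \emph{complete interpolating sequence} for $X$, with exponent $p$, if
\[
T_\Lambda:\ f\longmapsto \big(f(\lambda)/k(\lambda)\big)_{\lambda\in\Lambda}
\]
is an isomorphism of $X$ onto $\ell^p(\Lambda)$. For $\cF^p_\varphi$ the exponent is always $p$. In a Hilbert space, with $p=2$, the condition says that the normalized reproducing kernels at $\Lambda$ form a Riesz basis.

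The basic problem is to decide which Fock spaces have such sequences. There are none for $\varphi=|z|^2$ (K.~Seip \cite{Seip}), for $\Delta\varphi\asymp1$ (J.~Ortega-Cerd\`a and K.~Seip \cite{OS}), for doubling $\Delta\varphi$ (N.~Marco, X.~Massaneda and J.~Ortega-Cerd\`a \cite{MMO}), or for large regular radial weights (A.~Borichev, R.~Dhuez and K.~Kellay \cite{BDK}). A.~Borichev and Yu.~Lyubarskii \cite{BL} discovered that they do exist for small radial weights, the threshold being $(\log^+|z|)^2$; see also \cite{BBB,IY22}. At the threshold they were described by A.~Baranov, A.~Dumont, A.~Hartmann and K.~Kellay \cite{BDHK} for $p=2,\infty$, and by Y.~Omari \cite{Omari} for $1\le p<\infty$. K.~Kellay and Y.~Omari \cite{KO} have recently treated a larger class of small radial weights. For nonradial weights a sufficient condition is given in \cite{ILY}, but we know of no criterion.

An older problem of the same kind concerns a bounded convex domain $\Omega\subset\C$. When does the Smirnov space $E^2(\Omega)$, or the Bergman space $A^2(\Omega)$, have an unconditional basis of exponentials $\{e^{\lambda z}\}_{\lambda\in\Lambda}$? For convex polygons such bases were constructed by B.~Levin and Yu.~Lyubarskii \cite{LL} in $E^2(\Omega)$, in 1975, and by K.~Isaev \cite{Isaev} in $A^2(\Omega)$. The known negative results rely on curvature. There is no basis in $E^2(\Omega)$ if $\partial\Omega$ contains a smooth arc of nonzero curvature (V.~Lutsenko \cite{Lut}; see also \cite{LS94}). There is none in $A^2(\Omega)$ if the curvature exists and is nonzero at one boundary point (K.~Isaev and R.~Yulmukhametov \cite{IY07}). This leaves out all domains whose curvature vanishes wherever it exists. To our knowledge the general case has remained open.

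We solve the first problem for regular weights without any symmetry, and the second for all convex domains. Let $\varphi\in C^2(\C)$ with $\Delta\varphi>0$, and set $\rho:=(\Delta\varphi)^{-1/2}$. We call $\varphi$ \emph{regular} if, for some $A\ge1$,
\begin{equation}\label{reg}
\rho(w)\le A\rho(z)+\varepsilon_0|z-w|,\qquad z,w\in\C .
\end{equation}
Here $\varepsilon_0>0$ is a small absolute constant, fixed in the proof of Lemma \ref{mult}. Condition \eqref{reg} holds if $\Delta\varphi\asymp1$, and also if $\rho\in C^1$ and $\nabla\rho\to0$ at infinity. If $\rho$ is Lipschitz, then $t\varphi$ is regular for all large $t$. Adding a bounded function to $\varphi$ does not change $\cF^p_\varphi$. Up to such a change, the doubling weights are regular (see \cite{MMO}), and so is $\alpha(\log^+|z|)^2$ for large $\alpha$.

\begin{theorem}\label{T1}
Let $\varphi$ be regular and $1\le p\le\infty$. The space $\cF^p_\varphi$ has a complete interpolating sequence if and only if
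\begin{equation}\label{lin}
\sup_{z\in\C,\ r>0}\ \frac1r\int_{\D(z,r)}\sqrt{\Delta\varphi}\,dm<\infty .
\end{equation}
\end{theorem}

To describe the sequences, put
\[
d_\rho(z,w):=\frac{|z-w|}{\min\{\rho(z),\rho(w)\}} .
\]
We say that $\Lambda$ is \emph{separated} if $d_\rho$ is bounded away from zero on pairs of distinct points of $\Lambda$. It is \emph{relatively dense} if $\sup_z\inf_{\lambda\in\Lambda}d_\rho(z,\lambda)<\infty$. The letter $q$ always denotes the exponent conjugate to $p$.

\begin{theorem}\label{T2}
Let $\varphi$ be regular and $1<p<\infty$. Then $\Lambda$ is a complete interpolating sequence for $\cF^p_\varphi$ if and only if
\begin{enumerate}
\item[(a)] $\Lambda$ is separated;
\item[(b)] $\Lambda$ is relatively dense;
\item[(c)] $\Lambda$ is the zero set of an entire function $G$ with simple zeros such that
\[
W(z):=\frac{\rho(z)\,|G(z)|\,e^{-\varphi(z)}}{\dist(z,\Lambda)}
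\]
satisfies, for some $C$ and all discs $B=\D(z,r)$ with $r\ge\rho(z)$,
\begin{equation}\label{Ap}
\|W\|_{L^p(B)}\,\big\|(\rho W)^{-1}\big\|_{L^q(B)}\le Cr .
\end{equation}
\end{enumerate}
\end{theorem}

The third theorem has no regularity assumption.

\begin{theorem}\label{T3}
Let $\Omega$ be a bounded convex domain and let $\cH$ be $E^2(\Omega)$ or $A^2(\Omega)$. Then $\cH$ has an unconditional basis of exponentials if and only if $\Omega$ is a polygon. The number of sides is bounded in terms of the Riesz constants of the normalized basis alone.
\end{theorem}

The ``if'' part of Theorem \ref{T3} is the result of \cite{LL,Isaev} quoted above. We prove the rest.

The usual proofs of nonexistence (see \cite{BBB,BL}) rest on the divergence of $\sum|z-\lambda|^{-2}$, so they need $\Lambda$ to look two-dimensional somewhere. We show that a complete interpolating sequence is at most \emph{one}-dimensional (Theorem \ref{pack}). The passage from complete interpolating sequences to a weighted Hilbert transform, and then to a Muckenhoupt condition like \eqref{Ap}, goes back to Pavlov \cite{Pav} and Lyubarskii--Seip \cite{LS97}; see also \cite{BMS}. Here the unknown weight is eliminated, and what remains is a restriction on the geometry. A rigid counterpart is due to Belov, Mengestie and Seip \cite{BMSu}: the nodes of a unitary discrete Hilbert transform lie on a line or a circle.

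Section \ref{S2} contains the lemmas and the statement of Theorem \ref{pack}, which is proved in Section \ref{S3}. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S4}. Theorem \ref{T3} is proved in Section \ref{S5}, using only Lemma \ref{gen} and Theorem \ref{pack}. Examples are given in Section \ref{S6}.

We write $U\lesssim V$ if $U\le CV$ with $C$ independent of the variables involved, and $U\asymp V$ if $U\lesssim V\lesssim U$. For a complete interpolating sequence, $M:=\max\{\|T_\Lambda\|,\|T_\Lambda^{-1}\|\}$.

\section{Key lemmas and preliminary results}\label{S2}

We start with a standard fact.

\begin{lem}\label{gen}
Let $\Lambda$ be a complete interpolating sequence for $X$. There is an entire function $G$, with simple zeros and zero set $\Lambda$, such that the preimages under $T_\Lambda$ of the unit vectors are
\begin{equation}\label{elam}
e_\lambda(z)=\frac{k(\lambda)\,G(z)}{G'(\lambda)(z-\lambda)},\qquad\lambda\in\Lambda .
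\end{equation}
\end{lem}

\begin{proof}
Fix $\lambda_0\in\Lambda$, let $f$ be the preimage of the corresponding unit vector, and set $G=(z-\lambda_0)f$. For every zero $a$ of $G$ we have $G/(z-a)=f+(a-\lambda_0)f/(z-a)\in X$. This function cannot vanish on all of $\Lambda$. Hence $a\in\Lambda$ and $G'(a)\neq0$, and \eqref{elam} follows because $T_\Lambda$ is injective.
\end{proof}

The next lemma removes the constant $A$ from \eqref{reg}.

\begin{lem}\label{smooth}
A regular weight $\varphi$ differs by a bounded function from a weight $\tilde\varphi$ for which $\tilde\rho=(\Delta\tilde\varphi)^{-1/2}$ is of class $C^2$, $\tilde\rho\asymp\rho$, and
\[
|\nabla\tilde\rho|+\tilde\rho^{\,2}|\Delta\log\tilde\rho|\le C\varepsilon_0
\]
with an absolute constant $C$.
\end{lem}

\begin{proof}
In this proof $c,C,C_0$ are absolute. The function $\rho^*(z)=\sup_w(\rho(w)-\varepsilon_0|z-w|)$ is $\varepsilon_0$-Lipschitz and $\rho\le\rho^*\le A\rho$. So $\delta=\rho^*/(10\varepsilon_0)$ is $\frac1{10}$-Lipschitz. Let $\eta$ be a smooth radial probability density which is positive exactly on $\D(0,1)$, and put
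\[
Ph(z)=\int\eta\Big(\frac{z-w}{\delta(w)}\Big)\frac{h(w)}{\delta(w)^2}\,dm(w).
\]
On the support of the kernel $0.9\le\delta(z)/\delta(w)\le1.1$. Therefore
\[
C_0^{-1}\delta^{-2}\le P(\delta^{-2})\le C_0\delta^{-2}.
\]
The kernel of $P^2$ is at least $c\,\delta(w)^{-2}$ when $|z-w|\le\delta(w)$, as one sees by restricting the intermediate variable to $\D(\frac{z+w}2,\frac{\delta(w)}{10})$. Hence
\[
|\nabla^jPh|\le C\delta^{-j}P^2h,\qquad h\ge0,\quad j=1,2 .
\]
Since $\eta$ is radial, $\eta$ minus the Dirac mass at $0$ equals $\Delta E$, with $E$ integrable and supported in the closed unit disc. Thus $Ph-h$ is the Laplacian of $\int E(\frac{z-w}{\delta(w)})h(w)\,dm(w)$, a function bounded by $C\sup\delta^2|h|$.

Let $g=\Delta\varphi$, $\theta=1/(2C_0)$, and
\[
\tilde g=(1-\theta)\sum_{n\ge1}\theta^{n-1}P^ng=g+\sum_{n\ge0}\theta^n(P^{n+1}g-P^ng).
\]
The estimates above show that $\tilde g-g=\Delta v$ with $v$ bounded, that $\tilde g\asymp g$, and that
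\[
\tilde g\ge\tfrac12Pg\ge c(\varepsilon_0\delta)^{-2},\qquad |\nabla^j\tilde g|\le C\delta^{-j}\tilde g\quad(j=1,2).
\]
So $\tilde\varphi=\varphi+v$ has the required properties.
\end{proof}

Theorems \ref{T1} and \ref{T2} are not affected by this replacement. We therefore assume from now on that
\begin{equation}\label{stand}
|\nabla\rho|+\rho^2|\Delta\log\rho|\le\varepsilon ,
\end{equation}
where $\varepsilon=C\varepsilon_0$ is a small absolute constant. The following consequences will be used freely.
\begin{itemize}
\item If $r\ge\rho(z)$, then $\rho\le2r$ on $\D(z,r)$.
\item $\rho(z)+|z-w|\asymp\rho(w)+|z-w|$, and $\rho(w)\le(1+K)\rho(z)$ if $d_\rho(z,w)\le K$.
\item If $\Lambda$ is separated, the discs $\D(\lambda,2\rho(\lambda))$ have bounded overlap, and the number of $\lambda$ with $d_\rho(z,\lambda)\le K$ is bounded independently of $z$.
\item On $\D(z,4\rho(z))$ the weight $\varphi$ is a harmonic function plus $O(1)$, because the Green potential of $\Delta\varphi$ in this disc is uniformly bounded.
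\end{itemize}
The last fact and the sub-mean value inequality give, for entire $f$,
\begin{equation}\label{sub}
\sup_{\D(z,\rho(z))}\rho^{2/p}|f|e^{-\varphi}\lesssim\|fe^{-\varphi}\|_{L^p(\D(z,2\rho(z)))} .
\end{equation}

We now construct a substitute for the canonical products of the radial theory. Cutting the Riesz measure into rectangles of unit mass and placing a zero at each centre of mass is the method of Yulmukhametov \cite{Yul}; see also \cite{LM,MMO}. Under \eqref{stand} the resulting errors need not be summable. We cancel their tails exactly, by moving the zeros according to a fixed point equation.

\begin{lem}\label{mult}
For $|\beta|\le2$ there is an entire function $S_\beta$ with simple zeros, whose zero set $Z_\beta$ is separated, such that
\[
|S_\beta(z)|\asymp e^{\varphi(z)}\rho(z)^{\beta-1}\dist(z,Z_\beta),\qquad z\in\C .
\]
Every disc $\D(z,C_1\rho(z))$ contains at least four points of $Z_\beta$, where $C_1$ is absolute and $C_1\varepsilon\le1/10$. In particular $Z_\beta$ is relatively dense.
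\end{lem}

\begin{proof}
Let $\psi=\varphi+\beta\log\rho$ and $d\mu=\frac1{2\pi}\Delta\psi\,dm$. By \eqref{stand}, $\frac12\rho^{-2}\le\Delta\psi\le2\rho^{-2}$. So $\mu(\C)=\infty$, and $\mu(\D(z,10\rho(z)))>4$ for every $z$. The constants below are absolute and do not depend on $\varepsilon$, once it is small.

\emph{Step 1: a tiling.} Call a rectangle \emph{fat} if the ratio of its sides is at most $15$. A fat rectangle with centre $z$ and mass at most $1$ cannot contain $\D(z,10\rho(z))$, so its diameter is at most $C\rho(z)$.

A fat rectangle of integer mass $n\ge2$ can be cut, perpendicularly to its longer side, into two fat rectangles of positive integer mass. If the middle third has mass at least $1$, we cut there. Otherwise the rectangle has diameter $O(\rho)$, and the density of $\mu$ varies on it by a factor at most $5$. We then cut it into masses $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$, and each piece gets at least $1/15$ of the longer side.

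Thus every square of integer mass is tiled by fat rectangles of mass $1$, and their sides are comparable to $\rho$. Let such squares exhaust $\C$. A given compact set meets boundedly many tiles, so a diagonal argument yields a tiling $(R_j)$ of $\C$ with the same properties. Let $c_j$ be the centre of mass of $\mu|_{R_j}$ and $\rho_j=\rho(c_j)$. The density of $\mu$ is comparable to a constant on $R_j$, so there are $b,b_1>0$ with
\[
\D(c_j,2b\rho_j)\subset R_j\subset\D(c_j,b_1\rho_j).
\]

\emph{Step 2: the fixed point.} For continuous $Q:\C\to\C$ put $\|Q\|=\sup\rho|Q|$ and
\[
\lambda_j=c_j+\int_{R_j}Q\,dm .
\]
Choose $b_2>0$ so that $\|Q\|\le b_2$ implies $|\lambda_j-c_j|\le b\rho_j$. For such $Q$ the function
\[
F_j(z)=\log\frac{z-\lambda_j}{z-c_j}-\int_{R_j}\log\frac{z-w}{z-c_j}\,d\mu(w)+\int_{R_j}\frac{Q(w)}{z-w}\,dm(w)
\]
is holomorphic in $|z-c_j|>b_1\rho_j$; we use principal branches. By the choice of $c_j$ and $\lambda_j$ it vanishes to second order at infinity. Estimating on the circle $|z-c_j|=2b_1\rho_j$ and using the maximum principle, we get outside this circle
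\[
|F_j(z)|\le\frac{C\rho_j^2}{|z-c_j|^2},\qquad |F_j(z)-\tilde F_j(z)|\le\frac{C\rho_j^2\,\|Q-\tilde Q\|}{|z-c_j|^2},
\]
where $\tilde F_j$ corresponds to a second function $\tilde Q$.

Fix a smooth $\chi$, $0\le\chi\le1$, equal to $1$ on $\D(0,1)$ and supported in $\D(0,2)$. For $L\ge2b_1$ set
\[
\chi_j(z)=\chi\Big(\frac{z-c_j}{L\rho_j}\Big),\qquad \Phi(Q)=-\frac1\pi\sum_jF_j\,\bar\partial\chi_j .
\]
If $\varepsilon L\le1/100$, a point $z$ lies in the supports of at most $CL^2$ of the $\chi_j$, and $\rho_j\asymp\rho(z)$ for these $j$. Each term of the sum is at most $CL^{-3}/\rho_j$, and differences are estimated in the same way. Hence
\[
\|\Phi(Q)\|\le C/L,\qquad\|\Phi(Q)-\Phi(\tilde Q)\|\le(C/L)\|Q-\tilde Q\| .
\]
We fix $L$ large and then $\varepsilon$ small; this determines $\varepsilon_0$. Then $\Phi$ is a contraction of the ball $\|Q\|\le b_2$. Let $Q$ be its fixed point.

\emph{Step 3: the entire function.} Define on $\C$
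\[
U_j(z)=\log|z-\lambda_j|-\int_{R_j}\log|z-w|\,d\mu(w)+\re\int_{R_j}\frac{Q(w)}{z-w}\,dm(w).
\]
We have $\chi_jU_j=U_j-\re((1-\chi_j)F_j)$ and $\Delta=4\partial\bar\partial$. So, as distributions,
\[
\Delta(\chi_jU_j)=2\pi(\delta_{\lambda_j}-\one_{R_j}\mu)+4\re\partial\big(\pi\one_{R_j}Q+F_j\bar\partial\chi_j\big).
\]
The sum over $j$ is locally finite, and the last terms add up to zero because $Q=\Phi(Q)$. Thus $u=\psi+\sum_j\chi_jU_j$ satisfies $\Delta u=2\pi\sum_j\delta_{\lambda_j}$. It follows that $u=\log|S_\beta|$ for an entire function with zero set $Z_\beta=\{\lambda_j\}$.

The statements about $Z_\beta$ hold because $\D(\lambda_j,b\rho_j)\subset R_j$ and at least four tiles meet $\D(z,10\rho(z))$. Finally, $U_j=\log(|z-\lambda_j|/\rho_j)+O(1)$ on the support of $\chi_j$. By separation, $\sum_j\chi_jU_j=\log(\dist(z,Z_\beta)/\rho(z))+O(1)$, which is the required estimate.
\end{proof}

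\begin{lem}\label{peak}
In $\cF^p_\varphi$, $1\le p\le\infty$, we have $k\asymp\rho^{-2/p}e^{\varphi}$. For every $a\in\C$ there is $f_a\in\cF^p_\varphi$ such that
\[
\|f_a\|_{p,\varphi}\lesssim1,\qquad|f_a(a)|\gtrsim k(a),\qquad
\|f_ae^{-\varphi}\|_{L^p(\{d_\rho(\cdot,a)>K\})}\lesssim1/K\quad(K\ge1).
\]
\end{lem}

\begin{proof}
Let $a_1,\dots,a_4$ be the four points of $Z_1$ nearest to $a$, and set
\[
f_a(z)=\rho(a)^{3-2/p}\,\frac{S_1(z)}{(z-a_1)\cdots(z-a_4)},\qquad t(z)=1+\frac{|z-a|}{\rho(a)} .
\]
Lemma \ref{mult} gives $|f_a(a)|e^{-\varphi(a)}\gtrsim\rho(a)^{-2/p}$ and
\[
|f_a(z)|e^{-\varphi(z)}\lesssim\rho(a)^{-2/p}\,\frac{\rho(z)}{\rho(a)}\,t(z)^{-4}.
\]
For $|z-a|\le2C_1\rho(a)$ this follows from separation. For other $z$ it follows from $|z-a_i|\asymp|z-a|$ and $\dist(z,Z_1)\lesssim\rho(z)$.

Since $\rho(z)/\rho(a)\le t(z)$, we get $\|f_a\|_{p,\varphi}\lesssim1$. Together with \eqref{sub} this proves the estimate of $k$. If $d_\rho(z,a)>K$, then $t(z)>K$ or $\rho(z)/\rho(a)<t(z)/K$. These two regions contribute $O(K^{2/p-3})$ and $O(1/K)$ to the norm.
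\end{proof}

All our necessary conditions come from the following theorem, in which no weight appears.

\begin{thm}\label{pack}
Let $\Lambda$ be a complete interpolating sequence for $X$ with exponent $p\in[1,\infty]$. Let $G$ be as in Lemma \ref{gen} and $v_\lambda=|G'(\lambda)|/k(\lambda)$. Suppose that a finite set $J\subset\Lambda$, radii $r_\lambda>0$ and a constant $A_0$ satisfy:
\begin{enumerate}
\item[(i)] on each disc $\D(\lambda,r_\lambda)$, $\lambda\in J$, the function $\log k$ differs from a harmonic function by at most $A_0$;
\item[(ii)] $\big\|\big(\sup_{\D(\lambda,r_\lambda)}|f|/k\big)_{\lambda}\big\|_{\ell^p(J)}\le A_0\|f\|$ for all $f\in X$.
\end{enumerate}
If $J$ lies in a disc of radius $R\ge\max_Jr_\lambda$, then
\begin{equation}\label{packing}
\sum_{\lambda\in J}r_\lambda\ \le\ \|(r_\lambda v_\lambda)\|_{\ell^p(J)}\,\|(1/v_\lambda)\|_{\ell^q(J)}\ \le\ CR ,
\end{equation}
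where $C$ depends only on $A_0$ and $M$. Moreover, the matrix $H_0$ with zero diagonal and entries $\sqrt{r_\lambda r_\gamma}/(\lambda-\gamma)$ has norm at most $C$ on $\ell^2(J)$.
\end{thm}

\section{Proof of Theorem \ref{pack}}\label{S3}

By (i) there are holomorphic functions $g_\lambda$ on $\D(\lambda,r_\lambda)$ with $e^{-A_0}\le|g_\lambda|/k\le e^{A_0}$. By Cauchy's inequality and (ii), the operator
\[
Df=\big(r_\lambda\,(f/g_\lambda)'(\lambda)\big)_{\lambda\in J}
\]
maps $X$ to $\ell^p(J)$ with norm at most $A_0e^{A_0}$. Consider the matrix of $DT_\Lambda^{-1}$ on $\ell^p(J)$. For $\lambda\ne\gamma$ we have $e_\gamma(\lambda)=0$, so by \eqref{elam} its entry is
\[
(De_\gamma)_\lambda=\frac{r_\lambda\,G'(\lambda)}{g_\lambda(\lambda)}\cdot\frac1{\lambda-\gamma}\cdot\frac{k(\gamma)}{G'(\gamma)} .
\]
Deleting the diagonal of a matrix at most doubles its norm on $\ell^p$. After multiplying on both sides by bounded diagonal matrices, we find that
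\[
H_{\lambda\gamma}=\frac{r_\lambda v_\lambda}{(\lambda-\gamma)\,v_\gamma}\quad(\lambda\ne\gamma),\qquad H_{\lambda\lambda}=0,
\]
satisfies $\|H\|\le2MA_0e^{2A_0}$ on $\ell^p(J)$.

Let $z_0$ be the centre of the disc containing $J$, and $Z=\diag(\lambda-z_0)$. Then
\[
ZH-HZ+\diag(r_\lambda)=\big(r_\lambda v_\lambda/v_\gamma\big)_{\lambda,\gamma\in J}.
\]
The left side has norm at most $(2\|H\|+1)R$. The right side has rank one, and its norm is $\|(r_\lambda v_\lambda)\|_p\|(1/v_\lambda)\|_q$. This proves the second inequality in \eqref{packing}. The first one is H\"older's inequality.

Finally, $H=UH_0U^{-1}$ with $U=\diag(\sqrt{r_\lambda}\,v_\lambda)$. Its transpose $-U^{-1}H_0U$ has norm $\|H\|$ on $\ell^q(J)$. Stein's interpolation theorem for the family $U^{1-2\zeta}H_0U^{2\zeta-1}$, $0\le\re\zeta\le1$, gives $\|H_0\|_{\ell^2\to\ell^2}\le\|H\|$ at $\zeta=1/2$. \qed

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S4}

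Given $\Lambda$ and $G$, define $e_\lambda$ by \eqref{elam}, $v_\lambda$ as in Theorem \ref{pack}, and $W$ as in Theorem \ref{T2}, extended to $\Lambda$ by continuity. From the definitions and Lemma \ref{peak},
\begin{equation}\label{eW}
|e_\lambda(z)|e^{-\varphi(z)}=\frac{W(z)\dist(z,\Lambda)}{v_\lambda\,\rho(z)\,|z-\lambda|},\qquad v_\lambda\asymp\rho(\lambda)^{2/p-1}W(\lambda).
\end{equation}

\subsection{Sufficient conditions}
Assume (a), (b) and (c). In Steps 1 and 2 we allow $1\le p\le\infty$.

\smallskip
\emph{Step 1: $W\asymp W(z_0)$ on $\D(z_0,\rho(z_0))$, uniformly in $z_0$.} Write $\rho_0=\rho(z_0)$. By (a) and (b),
\[
\frac{\dist(z,\Lambda)}{\rho(z)}\asymp\prod_{\lambda\in\Lambda\cap\D(z_0,3\rho_0)}\frac{|z-\lambda|}{\rho_0},\qquad z\in\D(z_0,2\rho_0).
\]
Hence $W\asymp e^u$ on $\D(z_0,2\rho_0)$ with $u$ harmonic. The sub-mean value inequality for $e^{\pm u}$, and \eqref{Ap} with $r=2\rho_0$, give $\sup W\cdot\sup W^{-1}\lesssim1$ on $\D(z_0,\rho_0)$.

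\smallskip
\emph{Step 2: reduction to a positive operator.} Put
\[
I_Wh(z)=W(z)\int_\C\frac{h(w)\,dm(w)}{\rho(w)W(w)\,(\rho(z)+|z-w|)} .
\]
We claim that $\Lambda$ is complete interpolating provided that
\begin{equation}\label{two}
W\notin L^p(\C)\quad\text{and}\quad I_W\text{ is bounded on }L^p(\C).
\end{equation}
The operator $T_\Lambda$ is bounded by (a), \eqref{sub} and Lemma \ref{peak}.

Suppose that $T_\Lambda f=0$, so that $f=hG$ with $h$ entire. Around any $z$ there is a circle of radius in $[\rho(z)/2,\rho(z))$ at distance $\gtrsim\rho(z)$ from $\Lambda$. On this circle $|h|W\asymp|f|e^{-\varphi}$. The maximum principle, Step 1 and \eqref{sub} give
\[
|h(z)|W(z)\lesssim\rho(z)^{-2/p}\|fe^{-\varphi}\|_{L^p(\D(z,2\rho(z)))},
\]
and therefore $hW\in L^p(\C)$. For $B=\D(z,r)$ with $r\ge\rho(z)$, \eqref{Ap} yields
\[
|h(z)|\le\frac{2}{\pi r}\int_B\frac{|h|}\rho\,dm\le\frac2{\pi r}\|hW\|_p\,\|(\rho W)^{-1}\|_{L^q(B)}\lesssim\frac{\|hW\|_p}{\|W\|_{L^p(B)}} .
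\]
Letting $r\to\infty$ we get $h=0$. So $T_\Lambda$ is injective.

Now let $(c_\lambda)\in\ell^p(\Lambda)$ and $h=\sum_\lambda|c_\lambda|\rho(\lambda)^{-2/p}\one_{\D(\lambda,\rho(\lambda))}$, so that $\|h\|_p\lesssim\|(c_\lambda)\|_p$. Since $\dist(z,\Lambda)\lesssim\min\{\rho(z),|z-\lambda|\}$, \eqref{eW} and Step 1 give
\[
\sum_\lambda|c_\lambda e_\lambda(z)|e^{-\varphi(z)}\lesssim W(z)\sum_\lambda\frac{|c_\lambda|}{v_\lambda(\rho(z)+|z-\lambda|)}\lesssim I_Wh(z).
\]
The middle series converges at some point, hence locally uniformly. So $f=\sum c_\lambda e_\lambda$ is entire, belongs to $\cF^p_\varphi$, and satisfies $T_\Lambda f=(c_\lambda)$. The claim is proved.

\smallskip
\emph{Step 3: \eqref{two} holds when $1<p<\infty$.} Let $d\nu=W^pdm$ and $d\sigma=(\rho W)^{-q}dm$. For $B=\D(z,r)$ with $r\ge\rho(z)$, H\"older's inequality and \eqref{Ap} give
\begin{equation}\label{hold}
\frac{\pi r}2\le\int_B\frac{dm}\rho\le\nu(B)^{1/p}\sigma(B)^{1/q}\lesssim r .
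\end{equation}
Comparing $B$ with $2B$, and using Step 1 for smaller discs, we see that $\nu$ and $\sigma$ are doubling. In particular $\nu(\C)=\infty$, that is, $W\notin L^p(\C)$.

Given $z$ and $w$, put $r=\rho(z)+|z-w|$. By \eqref{hold} and Chebyshev's inequality there is a constant $c>0$ such that $cr\le\rho(\zeta)\le2r$ on a subset of $\D(z,r)$ of area at least $r^2$. For these $\zeta$, both $z$ and $w$ lie in $B_\zeta=\D(\zeta,2\rho(\zeta)/c)$. Hence
\[
\frac1{\rho(z)+|z-w|}\le8\int_\C\one_{B_\zeta}(z)\one_{B_\zeta}(w)\,\frac{dm(\zeta)}{\rho(\zeta)^3}.
\]
By doubling and Step 1,
\[
\rho(\zeta)^{-3}\nu(B_\zeta)\sigma(B_\zeta)\asymp W(\zeta)^{p/q}\big(\rho(\zeta)W(\zeta)\big)^{-q/p}.
\]
Let $g,h\ge0$, $g_1=gW^{1-p}$ and $h_1=h(\rho W)^{q-1}$. Then $\|g_1\|_{L^q(\nu)}=\|g\|_q$ and $\|h_1\|_{L^p(\sigma)}=\|h\|_p$. With $\cM_\nu$ and $\cM_\sigma$ the centred maximal operators, we obtain
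\begin{align*}
\int g\,I_Wh\,dm&\lesssim\int\Big(\int_{B_\zeta}g_1\,d\nu\Big)\Big(\int_{B_\zeta}h_1\,d\sigma\Big)\frac{dm(\zeta)}{\rho(\zeta)^3}\\
&\lesssim\int(\cM_\nu g_1)\,W^{p/q}\,(\cM_\sigma h_1)\,(\rho W)^{-q/p}\,dm\\
&\le\|\cM_\nu g_1\|_{L^q(\nu)}\|\cM_\sigma h_1\|_{L^p(\sigma)}\lesssim\|g\|_q\|h\|_p ,
\end{align*}
by the maximal theorem for doubling measures \cite[Ch.~I]{Stein}. This proves the sufficiency in Theorem \ref{T2}.

\smallskip
\emph{Step 4: existence.} Assume \eqref{lin}. Take $G=S_\beta$ and $\Lambda=Z_\beta$. Then (a) and (b) hold and $W\asymp\rho^\beta$. For $1<p<\infty$ choose $\beta=-1/p$. The left side of \eqref{Ap} is then comparable to $\int_B\rho^{-1}dm$, so (c) holds and we are done.

For $p=1,\infty$, note that $1/\rho$ is a Muckenhoupt $A_1$ weight. Indeed, if $r\ge\rho(z)$, its mean over $\D(z,r)$ is $O(1/r)$ and its infimum there is at least $1/(2r)$. On smaller discs it is comparable to a constant. The reverse H\"older inequality \cite[Ch.~V]{Stein} gives $\tau\in(0,1)$ such that
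\[
\int_{\D(z,r)}\rho^{-1-\tau}dm\lesssim r^{1-\tau},\qquad r\ge\rho(z).
\]
Summing over dyadic annuli, we get
\[
\int_\C\frac{\rho(w)^{-1-\tau}}{\rho(z)+|z-w|}\,dm(w)\lesssim\rho(z)^{-\tau}.
\]
Choose $\beta=\tau$ if $p=\infty$ and $\beta=-1-\tau$ if $p=1$. The first estimate gives \eqref{Ap}. The second gives the boundedness of $I_W$, directly for $p=\infty$ and by Fubini's theorem for $p=1$. Finally, $\rho^\tau$ is unbounded by \eqref{lin}, and $\rho^{-1-\tau}\notin L^1(\C)$ because $\rho(z)\le\rho(0)+|z|$. So \eqref{two} holds, and the sufficiency in Theorem \ref{T1} is proved.

\subsection{Necessary conditions}
Let $\Lambda$ be a complete interpolating sequence for $\cF^p_\varphi$, $1\le p\le\infty$, and let $G$ be given by Lemma \ref{gen}. Note that $|e_\lambda|\le Mk$ everywhere.

\smallskip
(a) By Lemma \ref{peak}, $k\asymp|g|$ on $\D(\lambda,\rho(\lambda))$ for some holomorphic $g$. The function $e_\lambda/g$ is uniformly bounded on this disc and has modulus $\asymp1$ at $\lambda$. So it has no zeros in $\D(\lambda,c\rho(\lambda))$ for some fixed $c>0$, and $\Lambda$ is separated.

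In view of \eqref{sub}, hypotheses (i) and (ii) of Theorem \ref{pack} now hold with $r_\lambda=\rho(\lambda)$ and with $A_0$ independent of $J$.

\smallskip
(b) Fix $z\in\C$ and $K\ge10$. With $f_z$ from Lemma \ref{peak}, write
\[
f_z=\sum_{d_\rho(\lambda,z)\le K}\frac{f_z(\lambda)}{k(\lambda)}\,e_\lambda+\tilde f .
\]
If $d_\rho(\lambda,z)>K$, then $d_\rho(\cdot,z)>K/4$ on $\D(\lambda,2\rho(\lambda))$. Hence \eqref{sub} and Lemma \ref{peak} give $\|\tilde f\|_{p,\varphi}\le M\|T_\Lambda\tilde f\|_p\lesssim1/K$. Fix $K$, independent of $z$, so large that $|\tilde f(z)|\le|f_z(z)|/2$. The sum has boundedly many terms and bounded coefficients. So there is $\lambda=\lambda(z)$ with
\[
d_\rho(\lambda,z)\le K,\qquad|e_\lambda(z)|\gtrsim k(z).
\]
In particular $\Lambda$ is relatively dense.

\smallskip
(c) Whenever $d_\rho(\lambda,z)\le K$, \eqref{eW} gives
\[
\frac{|e_\lambda(z)|}{k(z)}\asymp\frac{W(z)}{W(\lambda)}\cdot\frac{\dist(z,\Lambda)}{|z-\lambda|}.
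\]
Thus $W(z)\gtrsim W(\lambda(z))$. Let $\lambda^*(z)$ be a point of $\Lambda$ nearest to $z$ if $\dist(z,\Lambda)\le\rho(z)$, and let $\lambda^*(z)=\lambda(z)$ otherwise. Then $d_\rho(\lambda^*,z)\le K$ and $|z-\lambda^*|\le K\dist(z,\Lambda)$. So $|e_{\lambda^*}|\le Mk$ gives $W(z)\lesssim W(\lambda^*(z))$.

Let $B=\D(z_0,r)$ with $r\ge\rho(z_0)$. Let $J$ be the set of $\lambda\in\Lambda$ with $d_\rho(\lambda,z)\le K$ for some $z\in B$. It is finite, it lies in a disc of radius $O(r)$, and $\rho\lesssim r$ on $J$. Each set $\{d_\rho(\cdot,\lambda)\le K\}$ has area $O(\rho(\lambda)^2)$, and $\rho\asymp\rho(\lambda)$ on it. The two bounds for $W$ and \eqref{eW} therefore give
\[
\|W\|_{L^p(B)}\lesssim\|(\rho(\lambda)v_\lambda)\|_{\ell^p(J)},\qquad\|(\rho W)^{-1}\|_{L^q(B)}\lesssim\|(1/v_\lambda)\|_{\ell^q(J)} .
\]
Now \eqref{Ap} follows from Theorem \ref{pack}.

By H\"older's inequality, \eqref{Ap} implies $\int_B\rho^{-1}dm\lesssim r$. For $r<\rho(z_0)$ this bound is trivial. So \eqref{lin} holds, and Theorems \ref{T1} and \ref{T2} are proved. \qed

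\section{Proof of Theorem \ref{T3}}\label{S5}

Let $\omega$ be arc length on $\partial\Omega$ in the Smirnov case, and area on $\Omega$ in the Bergman case. Then $\cH$ is a closed subspace of $L^2(\omega)$. Suppose that $\{e^{\lambda z}\}_{\lambda\in\Lambda}$ is an unconditional basis of $\cH$. We shall find a row of points of $\Lambda$ in each of many directions, and then compare with \eqref{packing}.

\smallskip
\emph{Step 1: the space of Laplace transforms.} Let $X$ consist of the functions
\[
\hat g(\zeta)=\int e^{\zeta z}\,\overline{g(z)}\,d\omega(z),\qquad g\in\cH ,
\]
with $\|\hat g\|=\|g\|$. Then $k(\zeta)^2=\int|e^{\zeta z}|^2d\omega(z)$. A normalized unconditional basis of a Hilbert space is a Riesz basis. So $T_\Lambda$ is an isomorphism of $X$ onto $\ell^2(\Lambda)$, and $M$ is determined by the Riesz constants.

To check the division property, assume that $0\in\Omega$ and put $V_af(z)=\int_0^ze^{a(z-w)}f(w)\,dw$. We have $|V_af(z)|^2\lesssim\int_0^1|f(tz)|^2dt$. A change of variables, with the interior estimate for $f$ near $0$, gives in both cases $\|V_af\|^2\lesssim\int_\Omega|f|^2dm\lesssim\|f\|^2$. Also $V_a(e^{\zeta\,\cdot})=(e^{\zeta z}-e^{az})/(\zeta-a)$. So if $\hat g(a)=0$, then $\hat g/(\zeta-a)$ is the transform of $V_a^*g$.

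In the rest of the proof $c$ and $C$ are absolute, and the constants in $\lesssim$ and $\asymp$ depend only on $M$. The words ``$R$ large'' allow dependence on all the data.

\smallskip
\emph{Step 2: choice of directions.} Call $b\in\partial\Omega$ a \emph{contact point} if it lies on the boundary of a disc contained in $\Omega$. There is only one supporting line at such a point. Contact points are dense in $\partial\Omega$, since a boundary point nearest to an interior point is a contact point. If $\Omega$ is not a polygon, they therefore give infinitely many supporting lines. If $\Omega$ is a polygon, they give the lines of all its sides.

Let $b_1,\dots,b_N$ be contact points with distinct supporting lines. It suffices to prove that $N\lesssim1$. Let $n_j$ be the outer unit normal at $b_j$, and let $d_j(z)$ be the distance from $z$ to the $j$th line.

No point of $\overline\Omega$ lies on three of these lines. Otherwise the middle line would meet $\overline\Omega$ only at that point, which would then be a contact point with several supporting lines. By compactness,
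\begin{equation}\label{overlap}
\sum_{j=1}^Ne^{-Rd_j(z)/2}\le3,\qquad z\in\overline\Omega,\quad R\text{ large}.
\end{equation}

When $j$ is fixed we use $(z-b_j)\bar n_j$ and $\zeta n_j$ as new variables, still denoted by $z=x+iy$ and $\zeta$. This multiplies $\hat g$ by an exponential and $k$ by its modulus, which affects neither $|\hat g|/k$ nor hypothesis (i) of Theorem \ref{pack}. Now $b_j=0$, $\Omega\subset\{x<0\}$ and $d_j=|x|$. Put
\[
\Omega(d)=\{z\in\overline\Omega:\ |x|\le d\},\qquad s_j(d)=\max_{z\in\Omega(d)}|z| .
\]
The function $s_j$ is nondecreasing. Convexity and the inner disc give
\begin{equation}\label{s}
s_j(ud)\le u\,s_j(d)\quad(u\ge1),\qquad s_j(d)\ge c_j\sqrt d\quad(0<d\le1),
\end{equation}
with some $c_j>0$.

\smallskip
\emph{Step 3: the measure near the supporting line.} Let $R$ be large and $s=s_j(1/R)$. Put $\kappa=1$ in the Smirnov case and $\kappa=1/R$ in the Bergman case. For every closed disc $B$ of radius $r$ and every $n\ge1$,
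\begin{equation}\label{cap}
\omega(\Omega(n/R)\cap B)\le2\pi n\kappa r,\qquad\omega(\Omega(1/R))\ge\kappa s/4 .
\end{equation}
The first inequality is clear for area. For length it holds because the perimeter of convex sets is monotone under inclusion.

For the second, take $z_1\in\Omega(1/R)$ with $|z_1|=s$. It is an extreme point of $\Omega(1/R)$, so it lies on $\partial\Omega$. The arc $\partial\Omega\cap\Omega(1/R)$ contains $0$ and $z_1$, so its length is at least $s$. Also, for $R$ large, $s\ge2/R$ and $\Omega(1/R)$ contains the triangle with vertices $0$, $-1/R$, $z_1$. Its area is at least $s/(4R)$.

Let $d\omega_R=e^{-R|x|}d\omega$. We sum \eqref{cap} over $n$ with weights $e^{1-n}$, and use that $|z|\le ns$ on $\Omega(n/R)$. This gives
\begin{equation}\label{carl}
\omega_R(B)\le C\kappa r,\qquad\omega_R(\C)\le C\kappa s .
\end{equation}

\smallskip
\emph{Step 4: there is $L=L(M)\ge1$ such that $\Lambda$ meets $\D(t,L/s)$ for every $t\in[R,4R]$.} The idea, due to Isaev and Yulmukhametov \cite{IY07}, is that $\log k$ is almost harmonic away from $\Lambda$. Indeed,
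\[
k(\zeta)^2\asymp\sum_\lambda|e_\lambda(\zeta)|^2=|G(\zeta)|^2\sum_\lambda\frac1{v_\lambda^2|\zeta-\lambda|^2}.
\]
Suppose that $\Lambda\cap\D(t,2r)=\emptyset$. On $\overline{\D(t,r)}$ the last sum varies by a factor at most $9$, and $\log|G|$ is harmonic. Hence
\begin{equation}\label{mean}
\Theta:=\frac1{2\pi}\int_0^{2\pi}\log k(t+re^{i\theta})\,d\theta-\log k(t)\lesssim1 .
\end{equation}
On the other hand,
\[
\Psi(\xi):=\frac{k(t+\xi)^2k(t-\xi)^2}{k(t)^4}=\iint\cosh\big(2\re(\xi(z-w))\big)\,\frac{|e^{tz}|^2|e^{tw}|^2\,d\omega(z)\,d\omega(w)}{k(t)^4}.
\]
This is an integral against a probability measure, so $\Psi\ge1$. By \eqref{cap}, the pairs $z,w\in\Omega(1/R)$ with $|z-w|\ge s/100$ have $\omega\times\omega$-measure at least $c(\kappa s)^2$. By \eqref{carl}, $k(t)^2\le C\kappa s$. So these pairs have probability at least $c$, and
\[
2\Psi(\xi)\Psi(i\xi)\ge\Psi(\xi)+\Psi(i\xi)\ge c\,e^{s|\xi|/100}.
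\]
Taking logarithms and averaging over $|\xi|=r$, we get $8\Theta\ge sr/100-C$. With \eqref{mean} this gives $r\lesssim1/s$, as claimed.

\smallskip
\emph{Step 5: a scale that suits many directions.} Put $u=(8L)^4$. Say that $j$ is \emph{good} for $R$ if
\[
s_j(u/R)\le u^{3/4}s_j(1/R).
\]
The ratios $s_j(u^{1-n})/s_j(u^{-n})$, $1\le n\le l$, are at least $1$. By \eqref{s} their product is $O(u^{l/2})$ as $l\to\infty$. So at most $2l/3+O(1)$ of them exceed $u^{3/4}$. Summing over $j$, we see that there are arbitrarily large $R=u^n$ for which at least $N/4$ indices are good. Fix such a large $R$.

\smallskip
\emph{Step 6: one row of points.} Let $j$ be good, and consider the rectangle
\[
\Pi_j=\{t+i\eta:\ R\le t\le4R,\ |\eta|\le2L/s\}.
\]
By \eqref{s}, for $z\in\overline\Omega$,
\[
|z|\le\Big(1+\frac{R|x|}u\Big)s_j(u/R)\le\Big(u^{3/4}+\frac{R|x|}{8L}\Big)s .
\]
Hence, for $\zeta\in\Pi_j$,
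\begin{equation}\label{exp}
|e^{\zeta z}|\lesssim e^{-3R|x|/4}\quad\text{on }\overline\Omega,\qquad|e^{\zeta z}|\ge e^{-4-2L}\quad\text{on }\Omega(1/R).
\end{equation}
With \eqref{cap} and \eqref{carl} this gives
\begin{equation}\label{kconst}
k^2\asymp\kappa s\quad\text{on }\Pi_j .
\end{equation}

For $h\in L^2(R,4R)$, the entire function $F(z)=\int_R^{4R}h(t)e^{(t-R)z}dt$ lies in the Hardy space of $\{x<0\}$, with norm comparable to $\|h\|_2$. By \eqref{carl} and Carleson's embedding theorem \cite[Ch.~II]{Gar},
\[
\int|F|^2d\omega_R\le C\kappa\|h\|_2^2 .
\]
The part of $\omega_R$ on the line $x=0$ causes no difficulty, being at most $\kappa$ times length. For $|\eta|\le2L/s$, \eqref{exp} and the Cauchy--Schwarz inequality now give
\[
\Big|\int_R^{4R}h(t)\hat g(t+i\eta)\,dt\Big|^2=\Big|\int F(z)e^{(R+i\eta)z}\,\overline{g(z)}\,d\omega\Big|^2\lesssim\kappa\|h\|_2^2\int|g|^2e^{-R|x|/2}d\omega .
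\]
Taking the supremum over $\|h\|_2\le1$ and integrating in $\eta$, we obtain
\begin{equation}\label{bessel}
\int_{\Pi_j}|\hat g|^2dm\lesssim\frac\kappa s\int|g|^2e^{-Rd_j/2}d\omega .
\end{equation}

For each integer $0\le n\le Rs/(4L)$ put $t_n=2R+4Ln/s$, and choose by Step 4 a point of $\Lambda$ in $\D(t_n,L/s)$. Let $J_j$ be the set of these points, and let $r_\lambda=1/(2s)$ for $\lambda\in J_j$. Then
\begin{equation}\label{row}
\sum_{\lambda\in J_j}r_\lambda\ge\frac R{8L}.
\end{equation}
For $R$ large we have $2L/s\le R$, so the discs $\D(\lambda,2r_\lambda)$ are disjoint and lie in $\Pi_j$. The sub-mean value inequality, \eqref{kconst} and \eqref{bessel} give
\begin{equation}\label{rowB}
\sum_{\lambda\in J_j}\ \sup_{\D(\lambda,r_\lambda)}\frac{|\hat g|^2}{k^2}\lesssim\frac{s^2}{\kappa s}\int_{\Pi_j}|\hat g|^2dm\lesssim\int|g|^2e^{-Rd_j/2}d\omega .
\end{equation}

\smallskip
\emph{Step 7: conclusion.} In the original variables, $\Pi_j$ lies along the ray of direction $\bar n_j$, at distance $R$ from the origin. By \eqref{s} its width is $O(\sqrt R)$ as $R\to\infty$. So for $R$ large these rectangles are disjoint and lie in $\D(0,5R)$.

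Let $J$ be the union of the sets $J_j$ over the good indices. Hypothesis (i) of Theorem \ref{pack} holds by \eqref{kconst}. Hypothesis (ii) holds by \eqref{rowB} and \eqref{overlap}. In both, $A_0$ depends only on $M$, and not on $N$. By \eqref{row} and \eqref{packing},
\[
\frac N4\cdot\frac R{8L}\le\sum_{\lambda\in J}r_\lambda\lesssim R .
\]
Thus $N\lesssim1$, and Theorem \ref{T3} is proved. \qed

\section{Final remarks}\label{S6}

\textbf{1.} For a regular radial weight, \eqref{lin} amounts to $\rho(z)\asymp1+|z|$, which is the threshold found in \cite{BL}. For $\varphi=\alpha(\log^+|z|)^2$ and $\Lambda=\{e^{\delta+(n+1)/(2\alpha)}\}_{n\ge0}$ one has $W\asymp(1+|z|)^{-1/2-2\alpha\delta}$. Condition \eqref{Ap} then reads $\frac14-\frac1q<\alpha\delta<\frac1p-\frac14$, in agreement with the constants in \cite{Omari}.

\smallskip
\textbf{2.} Without symmetry, the answer depends on where the Laplacian is large and not on the growth of $\varphi$. Let $\Delta\varphi=\rho^{-2}$ with $\rho(z)=\varepsilon_0\inf_{n\ge1}(t_n+|z-2^n|)$. Then \eqref{lin} holds for any $t_n>0$, and the Riesz mass grows as fast as we wish if $t_n\to0$ rapidly.

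Next let $\rho=\varepsilon_0(1+\dist(\cdot,F))$. If $F$ is the set of positive integers whose decimal expansion omits the digit $9$, then \eqref{lin} holds. If $F$ is the set of all positive integers, then \eqref{lin} fails by a logarithmic factor, and there is no complete interpolating sequence for any $p$.

\smallskip
\textbf{3.} The bound for $H_0$ in Theorem \ref{pack} is a planar form of the weighted Hilbert inequality of Montgomery and Vaughan \cite{MV}. Apply it to the vector $(\sqrt{r_\lambda})$ and use Melnikov's symmetrization identity (see \cite{MMV}). This gives
\[
\sum_{\{\lambda,\gamma,\xi\}\subset J}\frac{r_\lambda r_\gamma r_\xi}{R(\lambda,\gamma,\xi)^2}\le C^2\sum_{\lambda\in J}r_\lambda ,
\]
where $R(\lambda,\gamma,\xi)$ is the circumradius of three distinct points. So complete interpolating sequences also satisfy the curvature condition of the theory of uniform rectifiability.

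\smallskip
\textbf{4.} Theorems \ref{T1} and \ref{T2} do not cover all subharmonic weights. In particular they leave out the slowest radial weights, for which we refer to \cite{BL,KO,Omari}. The smallness of $\varepsilon_0$ is essential to our construction in Lemma \ref{mult}. We do not know whether Theorem \ref{T1} holds with an arbitrary constant in place of $\varepsilon_0$.

\end{document}
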